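\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\Treg}{T_{\mathrm{reg}}}
\DeclareMathOperator{\Des}{Des}

\title{Mixing time of the biased card shuffling on a cycle,\\ for every bias}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the order of the mixing time of the biased card shuffling on a cycle, that is, of the ASEP on a ring with $N$ distinct species. If neighboring cards are exchanged at rates $1$ and $q$, the mixing time is of order $N^2\log(2+\min\{N,(1-q)^{-1}\})$, uniformly in $q\in[0,1]$. Thus any fixed bias removes the factor $\log N$ of the symmetric shuffle, and pre-cutoff holds if and only if the bias tends to zero. The main tool is an explicit solution of the Poisson equation for the current of the periodic ASEP. It comes from a self-duality, and it turns concavity of the flux into bounds on coalescence times.
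\end{abstract}

\section{Introduction}

Place cards labeled $1,\dots,N$ on the cycle $\Z_N=\Z/N\Z$, one at each site, and write $\sigma(x)$ for the card at $x$. Fix $q\in[0,1]$. In the \emph{biased card shuffling on the cycle}, the cards at $x$ and $x+1$ are exchanged at rate $1$ if $\sigma(x)<\sigma(x+1)$, and at rate $q$ otherwise, independently for each $x\in\Z_N$. This chain has a unique stationary law $\pi$. For $q<1$ small cards circulate in one direction and large cards in the other, so the chain is not reversible. Let
\[
d(t)=\max_{\sigma}\|\PP_\sigma[\sigma_t\in\cdot\,]-\pi\|_{\mathrm{TV}},
\qquad
\tmix(\varepsilon)=\inf\{t\ge0:d(t)\le\varepsilon\}.
\]
Throughout the paper we write
\[
b=1-q,\qquad L=\min\{N,1/b\},
\]
with $L=N$ when $q=1$.

\begin{theorem}\label{thm:main}
There are universal constants $c,C>0$ such that for all $N\ge4$, $q\in[0,1]$ and $\varepsilon\in(0,1/4]$,
\[
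cN^2\log(L/\varepsilon)\le\tmix(\varepsilon)\le CN^2\log(L/\varepsilon).
\]
Moreover, $d(t)\ge1-CL^{-1/4}$ for all $t\le cN^2\log L$.
\end{theorem}

Recall that a sequence of chains has \emph{cutoff} if $\tmix(\varepsilon)/\tmix(1-\varepsilon)\to1$ for every $\varepsilon\in(0,1/4]$. It has \emph{pre-cutoff} if the upper limit of this ratio is bounded uniformly in $\varepsilon$.

\begin{cor}\label{cor:pre}
Let $N\to\infty$ and $q=q_N$. The shuffle has pre-cutoff if and only if $q_N\to1$. For each fixed $q<1$ its mixing time is of order $N^2$ and there is no cutoff.
\end{cor}

\subsection{Background and related works}

On a segment the shuffle is reversible, and the effect of a bias is well understood. For $q=1$ it mixes in time of order $N^2\log N$ \cite{Wil}, with cutoff \cite{Lac1}. For fixed $q<1$ it mixes in time of order $N$ \cite{BBHM}, again with cutoff \cite{LL1}. The crossover between these regimes was studied for the exclusion process in \cite{LP,LL2}. For fixed $q<1$ the analysis rests on the fact that the stationary law lies close to a sorted deck. On the cycle the cards never settle.

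\medskip\noindent\textbf{The deck on the cycle.}
For $q=1$, cutoff was recently proved by Defant \cite{Def}. For $q<1$ the chain is the multi-species \emph{asymmetric simple exclusion process} (ASEP) on a ring. Its stationary law has been studied extensively, and is described by multi-line queues \cite{Ang,FM,Mar}. The chain also governs random walks on the affine Hecke algebra; see Lam \cite{Lam} for $q=0$, and Bufetov and Pahuja \cite{BP} for $0<q<1$ and fixed $N$. To our knowledge the order of its mixing time was not known for any fixed $q\in(0,1)$, nor was the way this order changes as $q\to1$.

\medskip\noindent\textbf{One species on the cycle.}
Recording only the positions of the $k\le N/2$ smallest cards gives the ASEP with $k$ particles. For $q=1$ it mixes in time of order $N^2\log(k+1)$; see \cite{Lac2} for the cutoff profile. In the asymmetric case Fill \cite{Fill} gave an upper bound of order $N^3$. The work closest to ours is that of Schmid and Sly \cite{SS}. For $q=0$ they proved that the mixing time is of order $N^2/\sqrt k$, and that two copies differing by one particle coalesce on the same time scale. They record the corresponding mixing statement for $0<q<1$ as a conjecture of Lacoin. Their proof uses periodic last passage percolation, which describes the process only when $q=0$. For fixed $q<1$, Aggarwal, Corwin and Schmid \cite{ACS} found the scaling limit of the periodic ASEP height function. Theorem~\ref{thm:main} needs information of another kind: exact coalescence, uniformly in the density and in the bias.

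\begin{center}
\begin{tabular}{|c|c|c|}
\hline
 & $k$ particles on the cycle & $N$ distinct cards on the cycle\\
\hline
$q=1$ & $N^2\log(k+1)$ \cite{Lac2} & $N^2\log N$, with cutoff \cite{Def}\\
$0<q<1$ & conjecturally $N^2/\sqrt k$ for fixed $q$ \cite{SS} & $N^2\log(2+L)$, Theorem~\ref{thm:main}\\
$q=0$ & $N^2/\sqrt k$ \cite{SS} & $N^2$, Theorem~\ref{thm:main}\\
\hline
\end{tabular}
\end{center}

At $q=0$ the coalescence bound of \cite{SS} is sharper than our Proposition~\ref{prop:fast}. The new content of Theorem~\ref{thm:main} is the range $0<q<1$, together with the uniformity in $q$. We do not obtain the exponent $1/2$ in Lacoin's conjecture, and we do not decide whether pre-cutoff can be upgraded to cutoff whenever $q_N\to1$.

\subsection{Our contribution and main tools}

As in \cite{BBHM,Wil}, we run all the single-species projections with the same clocks, and bound the time at which each forgets its initial state. We show that every projection does so at rate at least $c/N^2$. We also show that the projection with $k$ particles is faster by a power of $k$, once $k$ exceeds a power of $1/b$. So only polynomially many projections in $L$ are slow, which explains the factor $\log L$.

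Both estimates come from an explicit \emph{corrector} $\psi$, that is, a solution of the Poisson equation for the current. Given two coupled configurations, we evaluate a second difference of $\psi$ on them, their union and their intersection. While the configurations differ by $D$ particles, concavity of the flux gives this quantity a drift of order $-bD^2/N^2$. Coalescence times are therefore controlled by the smoothness of $\psi$. The formula for $\psi$ is an average over an independent \emph{stationary} configuration, and this makes smoothness estimates possible even when the process itself is far from equilibrium.

Several ingredients have predecessors. The duality behind $\psi$ moves a local update from one configuration to the other, in the spirit of the color-position symmetry of Hecke algebras \cite{Buf}. Its product form \eqref{eq:product} is of the same type as the orthogonal duality functions of Carinci, Franceschini and Groenevelt \cite{CFG}. An explicit corrector for the periodic KPZ equation appears in the work of Gu and Komorowski \cite{GK}. Concavity of the flux is used to control second class particles in \cite{BS}. The lower bound adapts Wilson's method \cite{Wil}. Apart from standard facts on martingales and on binomial and hypergeometric laws, the proofs are self-contained.

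\subsection*{Notation}
The letters $c,C$ denote positive universal constants that may change from line to line. We always assume $N\ge4$. A \emph{configuration} is a subset $\zeta\subset\Z_N$, identified with its indicator function. Its elements are \emph{particles} and the other sites are \emph{holes}. We write $\zeta+x$ and $\zeta-x$ for adding and removing a particle, and $\zeta(U)=|\zeta\cap U|$. Arcs are written as intervals.

\subsection*{Organization of the paper}
Section~\ref{sec:steps} reduces the main results to three propositions. Section~\ref{sec:corr} constructs the corrector. Section~\ref{sec:diff} proves the two estimates on the diffusive time scale, and Section~\ref{sec:fast} proves the faster coalescence of projections with many particles.

\section{Preliminaries and main steps}\label{sec:steps}

\subsection{Basic coupling and projections}

Attach two independent Poisson clocks, of rates $1$ and $q$, to each bond $(x,x+1)$. A ring of the first clock puts the two cards in decreasing order, and a ring of the second puts them in increasing order. The \emph{basic coupling} runs all initial decks with the same clocks.

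For each $k$ the set $\{x:\sigma_t(x)\le k\}$ evolves as an ASEP: the first clock replaces $10$ by $01$, and the second replaces $01$ by $10$. These sets, for $1\le k<N$, determine $\sigma_t$. We write $\cL$ for the generator of the ASEP. With $k$ particles, its unique stationary law is the uniform one.

Let $\eta,\eta'$ be configurations with $k$ particles, and put $D=|\eta\setminus\eta'|$. A bond is \emph{active} if one of its sites lies in $\eta\setminus\eta'$ and the other in $\eta'\setminus\eta$. Under the basic coupling, $D_t$ drops by one whenever a clock of an active bond rings, and it does not change otherwise. Let
\[
\tau=\inf\{t:D_t=0\},\qquad p_k(t)=\max_{\eta_0,\eta_0'}\PP[\tau>t].
\]
The Markov property gives $p_k(s+t)\le p_k(s)p_k(t)$. Reflecting the cycle and exchanging particles with holes gives $p_k=p_{N-k}$. Hence
\begin{equation}\label{eq:union}
d(t)\le2\sum_{1\le k\le N/2}p_k(t).
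\end{equation}

\subsection{Proof of the main result}

The first step holds for every bias and every density.

\begin{prop}\label{prop:diff}
If $1\le k\le N/2$ and $D_0=1$, then $\PP[\tau>CN^2]\le1/2$.
\end{prop}

The second step gains a power of $k$ when the bias is not too small.

\begin{prop}\label{prop:fast}
There are universal constants $\delta\in(0,1)$ and $k_0$ such that $p_k(N^2k^{-\delta})\le1/2$ whenever $k_0\le k\le N/2$ and $b\ge k^{-\delta}$.
\end{prop}

The third step gives the lower bounds.

\begin{prop}\label{prop:low}
We have $d(t)\ge\frac12e^{-4\pi^2t/N^2}$ for all $t\ge0$, and $d(t)\ge1-CL^{-1/4}$ for all $t\le cN^2\log L$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}: upper bound]
Any two configurations with $k$ particles are joined by a chain of at most $k$ pairs with $D=1$. Iterating Proposition~\ref{prop:diff} gives $p_k(t)\le2ke^{-ct/N^2}$. We use this for those $k\le N/2$ to which Proposition~\ref{prop:fast} does not apply; all of them satisfy $k\le k_0L^{1/\delta}$. For the other $k$ we have $p_k(t)\le2\cdot2^{-tk^\delta/N^2}$. So for $t\ge N^2$, \eqref{eq:union} gives
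\[
d(t)\le CL^{2/\delta}e^{-ct/N^2}+4\sum_{k\ge1}2^{-tk^\delta/N^2}\le CL^{2/\delta}e^{-ct/N^2}.
\]
The upper bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}: lower bound]
The first part of Proposition~\ref{prop:low} gives $\tmix(\varepsilon)\ge cN^2\log(1/\varepsilon)$ for $\varepsilon\le1/4$. This suffices when $L$ is below a universal constant. For larger $L$ the second part also gives $\tmix(\varepsilon)\ge cN^2\log L$, and we average the two bounds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pre}]
If $q_N\to1$, then $L\to\infty$. For every $\varepsilon$ we then have $\tmix(1-\varepsilon)\ge cN^2\log L$ for large $N$, and pre-cutoff follows. Otherwise $L$ is bounded along a subsequence. Along it $\tmix(1-\varepsilon)\le\tmix(1/4)=O(N^2)$, while $\tmix(\varepsilon)\ge cN^2\log(1/\varepsilon)$. So pre-cutoff fails, and therefore so does cutoff.
\end{proof}

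\begin{rem}
The upper bound also holds for any deck with repeated labels, since such a deck is a projection of ours. If the smallest and the largest label each occur at least $m$ times, then only the terms with $k\ge m$ are needed in \eqref{eq:union}. For $m$ larger than a universal constant and $b\ge m^{-\delta}$, this gives $\tmix(1/4)\le N^2m^{-\delta/2}$, however many species there are.
\end{rem}

\section{An explicit corrector: soft minimum and duality}\label{sec:corr}

In this section $q<1$, and we use the convention $0^0=1$.

\subsection{The Poisson equation}

A \emph{path} is a function $\phi:\Z_N\to\Z$ with increments in $\{-1,0,1\}$. Its set of \emph{descents} is $\Des(\phi)=\{z:\phi(z)<\phi(z-1)\}$, and its mean is $\bar\phi=N^{-1}\sum_z\phi(z)$. Let $(g_z)_{z\in\Z_N}$ be independent geometric variables with $\PP[g_z\ge r]=q^r$ for $r\ge0$. Define the soft minimum
\[
M(\phi)=\min_{z\in\Z_N}\big(\phi(z)-g_z\one[z\in\Des(\phi)]\big),\qquad F(\phi)=\E_g M(\phi).
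\]
For every integer $m\le\min\phi$,
\begin{equation}\label{eq:product}
\PP_g[M(\phi)\ge m]=\prod_{z\in\Des(\phi)}\big(1-q^{\phi(z)-m+1}\big).
\end{equation}

\begin{lemma}\label{lem:local}
Let $\phi^0$ be a path with $\phi^0(x-1)=\phi^0(x)=\phi^0(x+1)=j$, and let $\phi^\pm=\phi^0\pm\one_{\{x\}}$. Write $F^0,F^\pm$ for the corresponding values of $F$. Then
\[
F^+-F^0=q(F^--F^0),\qquad F^+-F^-=\E_g\,q^{\,j-M(\phi^0)}.
\]
\end{lemma}

\begin{proof}
The variable $r=j-M(\phi^0)$ is nonnegative, and it is independent of $g_x$ and $g_{x+1}$. We have
\[
M(\phi^+)=\min\{M(\phi^0),\,j-g_{x+1}\},\qquad M(\phi^-)=\min\{M(\phi^0),\,j-1-g_x\}.
\]
Also $\E(g_x-n)_+=q^{n+1}/b$ for every integer $n\ge-1$. Hence $F^0-F^+=\E q^{r+1}/b$ and $F^0-F^-=\E q^r/b$, and both identities follow.
\end{proof}

Two configurations $\eta,\xi$ of equal size determine a path $\phi$, up to an additive constant, by
\begin{equation}\label{eq:path}
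\phi(z)-\phi(z-1)=\xi(z)-\eta(z).
\end{equation}
Its descent set is $\eta\setminus\xi$. The \emph{corrector} is
\[
\psi(\eta)=\E\big[F(\phi)-\bar\phi\,\big],\qquad\text{with $\xi$ uniform among configurations of size $|\eta|$.}
\]
The additive constant does not affect $\psi$. Let $\kappa(\eta)$ be the number of bonds on which $\eta$ reads $10$; this equals the number on which it reads $01$. Its mean under the uniform law with $k$ particles is $\kappa_k=k(N-k)/(N-1)$.

\begin{lemma}\label{lem:poisson}
For every $\eta$ with $k$ particles,
\begin{equation}\label{eq:poisson}
\cL\psi(\eta)=-\frac bN\big(\kappa(\eta)-\kappa_k\big).
\end{equation}
If $x$ and $x+1$ are holes of $\zeta$, then
\begin{equation}\label{eq:u}
u_x(\zeta):=\psi(\zeta+(x+1))-\psi(\zeta+x)+\frac1N
=\E\Big[\one[\xi(x)=1,\,\xi(x+1)=0]\;q^{\phi(x)-M(\phi)}\Big],
\end{equation}
where $\phi$ is the path of $\zeta+x$ and a uniform $\xi$ of the same size. In particular $0\le u_x\le1$.
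\end{lemma}

\begin{proof}
Let $\cL$ act on $\eta$. Let $\cL^*$ act on $\xi$ as the mirror-image ASEP, with left jumps at rate $1$ and right jumps at rate $q$. A jump across $(x,x+1)$ changes $\phi$ only at $x$. In both processes the rate $1$ jumps raise $\phi(x)$ by one, and the rate $q$ jumps lower it by one. Thus $\cL\bar\phi=b\kappa(\eta)/N$ and $\cL^*\bar\phi=b\kappa(\xi)/N$.

We claim that $\cL F=\cL^*F$, bond by bond. Suppose first that one of $\eta,\xi$ is constant on the bond. A jump of the other one interchanges the increments $(0,1)$ and $(1,0)$, or the increments $(0,-1)$ and $(-1,0)$. This changes neither $\min\phi$ nor the multiset of heights of descents, so it does not change $F$. In the remaining cases $\phi$ is one of the three paths of Lemma~\ref{lem:local}, and the contributions of the bond are as follows.
\[
\begin{array}{c|c|c|c}
(\eta,\xi)\text{ on the bond}&\text{path}&\cL F&\cL^*F\\ \hline
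(10,10)&\phi^0&F^+-F^0&q(F^--F^0)\\
(01,01)&\phi^0&q(F^--F^0)&F^+-F^0\\
(10,01)&\phi^-&F^0-F^-&F^0-F^-\\
(01,10)&\phi^+&q(F^0-F^+)&q(F^0-F^+)
\end{array}
\]
Lemma~\ref{lem:local} proves the claim. Therefore
\[
\cL(F-\bar\phi)=\cL^*(F-\bar\phi)-\frac bN\big(\kappa(\eta)-\kappa(\xi)\big).
\]
The uniform law is stationary for $\cL^*$, so averaging over $\xi$ gives \eqref{eq:poisson}.

For \eqref{eq:u}, move the particle from $x$ to $x+1$. This raises $\bar\phi$ by $1/N$. It changes $F$ by $F^+-F^0$ if $\xi$ reads $10$ on the bond, by $F^0-F^-$ if $\xi$ reads $01$, and by zero otherwise. The two nonconstant patterns are equally likely given the rest of $\xi$. Now apply the second identity of Lemma~\ref{lem:local}.
\end{proof}

\subsection{Increments of the corrector}

For a hole $x$ of $\zeta$, write $\nabla_x\psi(\zeta)=\psi(\zeta+x)-\psi(\zeta)$. We use the following representation of second differences. Let $x,y$ be distinct holes of $\zeta$. Let $\xi$ be uniform of size $|\zeta|$, and let $x^*,y^*$ be two distinct holes of $\xi$, chosen uniformly. For $i,j\in\{0,1\}$ the configuration $\xi+ix^*+jy^*$ is uniform given its size. The path of the pair $(\zeta+ix+jy,\ \xi+ix^*+jy^*)$ can be normalized as
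\[
\phi_{ij}=\phi_{00}+i\one_I+j\one_J,\qquad I=[x^*,x),\quad J=[y^*,y),
\]
where $I$ is empty if $x^*=x$, and likewise for $J$. The means of these paths have zero mixed difference, so
\begin{equation}\label{eq:second}
\nabla_x\nabla_y\psi(\zeta)=\E\big[M(\phi_{11})-M(\phi_{10})-M(\phi_{01})+M(\phi_{00})\big].
\end{equation}
The four descent sets agree outside $Q=\{x,y,x^*,y^*\}$. Hence
\begin{equation}\label{eq:crudeM}
|M(\phi_{ij})-M(\phi_{00})|\le2+\sum_{z\in Q}g_z .
\end{equation}
The same comparison, using only $x$ and $x^*$, gives
\begin{equation}\label{eq:first}
|\nabla_x\psi(\zeta)|\le C/b .
\end{equation}

\subsection{A Lyapunov function for the basic coupling}

Let $\eta,\eta'$ have $k$ particles. Put $A=\eta\cup\eta'$ and $B=\eta\cap\eta'$, which have $k+D$ and $k-D$ particles. Define
\[
\Psi(\eta,\eta')=\psi(A)+\psi(B)-\psi(\eta)-\psi(\eta').
\]

\begin{lemma}\label{lem:lyap}
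The generator $\cG$ of the basic coupling satisfies
\[
\cG\Psi=-\frac{2bD^2}{N(N-1)}+\sum_{(x,x+1)\text{ active}}\theta_x,
\]
where
\[
\theta_x=b\,u_x(B)+\big[\nabla_x\psi(B)-\nabla_x\psi(A-x)\big]+q\big[\nabla_{x+1}\psi(B)-\nabla_{x+1}\psi(A-(x+1))\big].
\]
\end{lemma}

\begin{proof}
On an inactive bond, one of the restrictions of $\eta,\eta'$ contains the other, so $A$ and $B$ are updated by the ASEP rule. On an active bond $A$ reads $11$ and $B$ reads $00$, and the ASEP rule would leave them unchanged. Instead, the rate $1$ clock replaces $(A,B)$ by $(A-x,B+(x+1))$, and the rate $q$ clock replaces it by $(A-(x+1),B+x)$. So $\cG\Psi$ equals
\begin{equation}\label{eq:bulk}
\cL\psi(A)+\cL\psi(B)-\cL\psi(\eta)-\cL\psi(\eta')
\end{equation}
plus, for each active bond, the term
\[
\big[\nabla_{x+1}\psi(B)-\nabla_x\psi(A-x)\big]+q\big[\nabla_x\psi(B)-\nabla_{x+1}\psi(A-(x+1))\big]=\theta_x-\frac bN .
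\]
The quantity $\kappa$ is half the number of nonconstant bonds. Therefore $\kappa(\eta)+\kappa(\eta')-\kappa(A)-\kappa(B)$ is the number of active bonds. Also $\kappa_{k+D}+\kappa_{k-D}-2\kappa_k=-2D^2/(N-1)$. Substituting \eqref{eq:poisson} into \eqref{eq:bulk} completes the proof.
\end{proof}

\begin{lemma}\label{lem:time}
Suppose that $D_0\le r$.
\begin{enumerate}
\item[(i)] We have $\E\int_0^\infty D_t^2\,dt\le CN^2r/b^2$.
\item[(ii)] Let $T$ be a stopping time and let $\alpha>0$. Suppose that at all times $t\le T$ we have $b\,u_x(B_t)\le\alpha$ on active bonds, and $|\nabla_x\nabla_y\psi(\zeta)|\le\alpha$ whenever $B_t\subset\zeta$ and $\zeta+x+y\subset A_t$. Then
\[
\E[\tau\wedge T]\le CN^2r^2\alpha/b .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Dynkin's formula and Lemma~\ref{lem:lyap} give, for any bounded stopping time $T'$,
\[
\frac{2b}{N(N-1)}\,\E\int_0^{T'}D_t^2\,dt=\E\Psi_0-\E\Psi_{T'}+\E\int_0^{T'}\sum_{\text{active}}\theta_x\,dt .
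\]
Each active bond lowers $D$ at rate $1+q$. So the time integral of the number of active bonds has mean at most $r$.

By \eqref{eq:first}, $|\Psi|\le Cr/b$ and $|\theta_x|\le C/b$, which proves (i). For (ii), note that $\Psi$ telescopes into $D^2$ second differences, and that each bracket in $\theta_x$ telescopes into $2D-1$ of them. So $|\Psi|\le r^2\alpha$ and $|\theta_x|\le4r\alpha$ up to time $T$. Take $T'=T\wedge t$, let $t\to\infty$, and use that $D\ge1$ before $\tau$.
\end{proof}

\section{Estimates on the diffusive time scale}\label{sec:diff}

In this section we prove Propositions~\ref{prop:diff} and~\ref{prop:low}. When $bk$ is small, the $k$ smallest cards behave almost like independent walks. When it is not, we use the corrector.

\subsection{Contact times}

Fix $n\le N$. For $i\le n$, let $\chi_i$ be the indicator that card $i$ is adjacent to another card with label at most $n$.

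\begin{lemma}\label{lem:contact}
If $bn\le1/32$, then for every initial deck and every $T>0$,
\[
\Lambda:=\max_{i\le n}\E\int_0^T\chi_i\,dt\le2n(N+16T/N).
\]
\end{lemma}

\begin{proof}
Take distinct cards $i,j\le n$. Let $\Delta\in\{1,\dots,N-1\}$ be the difference of their positions modulo $N$, and let $f=\Delta(N-\Delta)$. Each card jumps in each direction at rate $1$ or $q$. The drift of card $i$ lies in $[-b,b]$, and it equals $b$ when $\chi_i=0$.

Suppose that the two cards are not adjacent. The increments of $f$ are $\pm(N-2\Delta)-1$, so
\begin{equation}\label{eq:driftf}
-4-2bN(\chi_i+\chi_j)\le\text{drift of }f\le-4q+2bN(\chi_i+\chi_j).
\end{equation}
Suppose next that they are adjacent. Exchanging them does not change $f$, and each of their two outward jumps raises $f$ by $N-3$. So the drift of $f$ is at least $2q(N-3)\ge N/4$.

Let $T_{ij}$ be the expected time in $[0,T]$ during which the two cards are adjacent. Since $0\le f\le N^2/4$, Dynkin's formula gives $NT_{ij}/4\le N^2/4+4T+4bN\Lambda$. Summing over $j$ yields $\Lambda\le n(N+16T/N)+16bn\Lambda$, and the lemma follows.
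\end{proof}

\subsection{Uniform smoothness of the corrector}

\begin{lemma}\label{lem:smooth}
Let $k\le N/2$, $bk\ge2^{-9}$ and $|\zeta|=k-1$. Then $|\nabla_x\nabla_y\psi(\zeta)|\le Cb$ for all distinct holes $x,y$ of $\zeta$.
\end{lemma}

\begin{proof}
By \eqref{eq:first} we may assume that $b$ is below a small universal constant. Then $q\ge1/2$ and $k$ is large. We use \eqref{eq:second}.

The number $|\zeta\cap\xi|$ is hypergeometric with mean at most $k/2$. By Hoeffding's inequality, $\phi_{00}$ has at least $k/4$ descents except with probability $e^{-ck}$. By \eqref{eq:crudeM} the exceptional event contributes at most $Ce^{-ck}/b\le C/(bk^2)\le Cb$. We now fix $\xi,x^*,y^*$ outside this event.

Let $m_0=\min\phi_{00}$. Every integer in $[m_0,\max\phi_{00})$ is the height of some descent, and no descent has another height. So the $i$th lowest descent has height at most $m_0+i-1$, and
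\[
\Sigma:=\sum_{z\in\Des(\phi_{00})}q^{\phi_{00}(z)-m_0}\ge\frac{1-q^{k/4}}{b}\ge\frac cb .
\]
In particular we may assume that $\Sigma\ge8$. The mixed difference of $F(\phi_{ij})$ is the sum over $m\in\Z$ of the mixed differences of $\PP_g[M(\phi_{ij})\ge m]$.

First let $m\le m_0$. Set $W=q^{m_0-m}\Sigma$, and define vectors
\[
v_{ij}(z)=q^{\phi_{ij}(z)-m+1}\one[z\in\Des(\phi_{ij})].
\]
Each entry is at most $W/\Sigma\le CbW$. Changing $i$ from $0$ to $1$ multiplies $v_{ij}(z)$ by $q^{\one_I(z)}$ for $z\notin\{x,x^*\}$, and the analogous statement holds for $j$. At most two descents of $\phi_{00}$ are lost in these changes. It follows that:
\begin{itemize}
\item $\|v_{ij}\|_1\ge W/16$ for all $i,j$;
\item changing one index changes the vector by at most $CbW$ in $\ell^1$;
\item $\|v_{11}-v_{10}-v_{01}+v_{00}\|_1\le Cb^2W+CbW\one_O$, where $O$ is the event that $\{x,x^*\}$ meets $\{y,y^*\}$.
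\end{itemize}
On $[0,1]^{\Z_N}$, the first and second partial derivatives of $v\mapsto\prod_z(1-v(z))$ are bounded by $e^{2-\|v\|_1}$. Interpolate bilinearly between the four vectors. By \eqref{eq:product}, the $m$th term is at most
\[
Ce^{-W/16}\big(b^2W^2+b^2W+bW\one_O\big)
\]
in absolute value. As $m$ varies, $W$ runs through a geometric sequence with ratio $q$. Hence $\sum_{m\le m_0}(W+W^2)e^{-W/16}\le C/b$, and these terms contribute at most $Cb+C\one_O$.

For $m>m_0+2$ all four probabilities vanish. For $m\in\{m_0+1,m_0+2\}$ they are at most $\PP_g[M(\phi_{ij})\ge m_0]\le e^{-\Sigma/16}\le Cb$. Finally, $O$ is the event that $y^*=x$ or $x^*=y$, so $\PP[O]\le4/N\le Cb$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:diff}]
If $b(k+1)>2^{-8}$, then $bk\ge2^{-9}$. By Lemma~\ref{lem:smooth} and the bound $u_x\le1$, Lemma~\ref{lem:time}(ii) applies with $r=1$, $T=\tau$ and $\alpha=Cb$. So $\E\tau\le CN^2$.

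Now suppose that $bn\le2^{-8}$, where $n=k+1$. Choose a deck with cards $1,\dots,k-1$ on $\eta_0\cap\eta_0'$, and with cards $k$ and $k+1$ on the two sites where $\eta_0$ and $\eta'_0$ differ. Then $\tau$ is the first time a clock rings on a bond that holds both of these cards. Define $f$ for these two cards as in the proof of Lemma~\ref{lem:contact}, and set $f=0$ from time $\tau$ on.

Before $\tau$, the drift of $f$ is at most $-2+2bN(\chi_k+\chi_{k+1})$. When the cards are not adjacent, this is \eqref{eq:driftf}. When they are adjacent, the drift is at most $2(N-3)-(1+q)(N-1)=b(N-1)-4$. By Lemma~\ref{lem:contact} with $T=N^2$,
\[
2\,\E[\tau\wedge N^2]\le N^2/4+4bN\cdot34nN\le N^2 .
\]
Thus $\PP[\tau>N^2]\le1/2$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Proposition~\ref{prop:low}]
Let $\omega=e^{2\pi i/N}$, $\lambda=\omega-1+q(\omega^{-1}-1)$ and $\gamma=-\operatorname{Re}\lambda$. Then $8/N^2\le\gamma\le4\pi^2/N^2$. The position $X_t$ of card $1$ is a random walk, and $|\E\omega^{X_t}|=e^{-\gamma t}$. Under $\pi$ this expectation is zero, which gives the first bound.

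For the second bound we may assume that $L$ is large. Let $k=\lfloor\sqrt L\rfloor$, so that $bk^2\le1$, $bk\le1/32$ and $k\le N/2$. Let $\eta_t$ be the set of positions of the $k$ smallest cards, started from an arc. Put $h(\eta)=\sum_{x\in\eta}\omega^x$. Then $|h(\eta_0)|\ge k/2$, and
\[
\cL h=\lambda h+\mathcal E,\qquad \mathcal E(\eta)=-b(\omega-1)\sum_{x:\ x,x+1\in\eta}\omega^x .
\]
Let $\mathcal M$ be the Dynkin martingale of $h$. Then
\[
h(\eta_t)-e^{\lambda t}h(\eta_0)=\int_0^te^{\lambda(t-s)}\,d\mathcal M_s+\int_0^te^{\lambda(t-s)}\mathcal E(\eta_s)\,ds .
\]
The first integral has second moment at most $2k(2\pi/N)^2/(2\gamma)\le Ck$. By Lemma~\ref{lem:contact} with $n=k$, the second has absolute mean at most $Cbk^2(1+t/N^2)\le C(1+t/N^2)$.

For $t\le N^2\log k/(16\pi^2)$ we have $|e^{\lambda t}h(\eta_0)|\ge k^{3/4}/2$. So $|h(\eta_t)|\ge k^{3/4}/4$ with probability at least $1-Ck^{-1/2}$. Under the uniform law $\E|h|^2=k(N-k)/(N-1)\le k$, so the same event has probability at most $16k^{-1/2}$. Hence $d(t)\ge1-Ck^{-1/2}$.
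\end{proof}

\section{Faster coalescence with many particles}\label{sec:fast}

In this section we prove Proposition~\ref{prop:fast}. The mixed difference in \eqref{eq:second} vanishes when all near-minimizers of the path lie in one arc that avoids $Q$. We show that this is likely for \emph{regular} configurations, and that a stationary ASEP stays regular for time $N^2$. Throughout, $k\le N/2$ is larger than a universal constant, and $\rho=k/N$.

\subsection{Regular configurations}

Set
\[
\ell=\lceil k^{1/4}/\rho\rceil,\qquad S=\lfloor\tfrac14\log_4k\rfloor,\qquad
\ell_{-1}=0,\qquad \ell_s=4^s\lceil k^{1/2}/\rho\rceil\quad(0\le s\le S).
\]
Note that $\ell_S\le2Nk^{-1/4}$. For a configuration $\zeta$, a site $y$ and $0\le s\le S$, put
\[
Z_s(\zeta,y)=\frac{\zeta\big((y+\ell_{s-1},\,y+\ell_s]\big)-\rho(\ell_s-\ell_{s-1})}{2^sk^{1/4}} .
\]
For $a\ge1$, call $\zeta$ \emph{$a$-regular} if every arc of $\ell$ sites holds at most $ak^{1/4}$ particles, and $\sum_{s=0}^S|Z_s(\zeta,y)|\le aS$ for every $y$.

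This property is stable. If $\zeta$ is $a$-regular, then $\zeta'$ is $3a$-regular in each of the following cases:
\begin{enumerate}
\item[(P1)] $\zeta'$ is obtained from a rotation of $\zeta$ by moving each particle by at most $\ell$;
\item[(P2)] $\zeta'$ differs from $\zeta$ in at most $k^{1/4}$ sites.
\end{enumerate}
Indeed, the count in any arc changes by at most $4ak^{1/4}$, so $\sum_s|Z_s|$ changes by at most $8a\le2aS$. The condition on arcs of $\ell$ sites is immediate.

Let $\xi$ be a uniform configuration whose size $n$ satisfies $|n-k|\le k^{1/4}$, and let $p=n/N$. We use the following standard comparison.
\begin{enumerate}
\item[(B)] On any set of at most $N/2$ sites, the law of $\xi$ has density at most $C$ with respect to independent Bernoulli$(p)$ variables.
\end{enumerate}
For a set of $m$ sites this density has the form $\PP[\mathrm{Bin}(N-m,p)=j]/\PP[\mathrm{Bin}(N,p)=n]$, and the bound follows from Stirling's formula.

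Under the Bernoulli law the variables $Z_s(\xi,y)$, $0\le s\le S$, are independent. Their means tend to $0$ as $k\to\infty$, their variances lie in $[c,C]$, and $\E e^{|Z_s|}\le C$. Since $S\ge c\log k$, Markov's inequality and (B) give a universal $a_0\ge1$ such that
\begin{equation}\label{eq:Ztail}
\PP\Big[\sum_{s=0}^S|Z_s(\xi,y)|>a_0S\Big]\le k^{-12}\qquad\text{for each }y .
\end{equation}
From now on we fix $a=a_0+6$.

\begin{lemma}\label{lem:reg}
Let $(\eta_t)$ be the stationary ASEP with $k$ particles, and let $\Treg$ be the first time at which it is not $3a$-regular. Then $\PP[\Treg\le N^2]\le Ck^{-3}$.
\end{lemma}

\begin{proof}
\emph{A fixed time.} Take a grid of at most $2k^{3/4}$ sites with spacing at most $\ell$. By \eqref{eq:Ztail} and a Chernoff bound, the following holds with probability at least $1-k^{-10}$: each grid point $y$ satisfies $\sum_s|Z_s(\eta_t,y)|\le a_0S$ and $\eta_t((y,y+\ell])\le2k^{1/4}$. We may choose the grid so that every arc of $\ell$ sites is covered by three of these arcs, and so holds at most $6k^{1/4}$ particles. Shifting $y$ by at most $\ell$ then changes the sum by at most $24$. Hence
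\begin{equation}\label{eq:static}
\PP[\eta_t\text{ is not $a$-regular}]\le k^{-10}.
\end{equation}

\emph{Short times.} Let $s_0=N^2/(1600k^7)$. We claim that from \emph{any} initial configuration, with probability at least $1/2$, the configurations $\eta_0$ and $\eta_s$ are related as in (P1) for all $s\le s_0$.

Lift the particle positions to $\Z$ as $x_i<x_{i+1}$, with $x_{i+k}=x_i+N$. Let $G_i=x_{i+1}-x_i-1$ be the gaps, indexed so that $G_0(0)\ge N/k-1\ge N/(2k)$. Put $Y_i(s)=\int_0^s\one[G_i(u)=0]\,du$. Then
\[
x_i(s)=x_i(0)+bs-Y_i(s)+qY_{i-1}(s)+m_i(s),
\]
where $m_i$ is a martingale with $\E m_i(s)^2\le2s$. Consequently
\begin{equation}\label{eq:gap}
G_i(s)=G_i(0)+(1+q)Y_i(s)-Y_{i+1}(s)-qY_{i-1}(s)+m_{i+1}(s)-m_i(s).
\end{equation}
Let $\mu=N/(20k^3)$. By Doob's inequality, with probability at least $1/2$ we have $|m_i(s)|\le\mu$ for all $i$ and all $s\le s_0$. Assume this event.

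Consider a time $s\le s_0$ that is not later than the first zero of $G_0$, so that $Y_0(s)=Y_k(s)=0$. The function $Y_i$ increases only when $G_i=0$, and all the $Y_j$ are continuous and nondecreasing. Applying \eqref{eq:gap} at the zeros of $G_i$ gives
\[
(1+q)Y_i(s)\le Y_{i+1}(s)+qY_{i-1}(s)+2\mu\qquad(0<i<k).
\]
The nonnegative sequence $V_i=2\mu(k^2-i^2)$ satisfies $(1+q)V_i\ge V_{i+1}+qV_{i-1}+4\mu$. So $Y_i(s)-V_i$ cannot attain its maximum over $0\le i\le k$ at an interior index, and therefore $Y_i(s)\le2\mu k^2$ for all $i$. By \eqref{eq:gap}, $G_0(s)\ge N/(2k)-6\mu k^2>0$. Thus $G_0$ does not vanish on $[0,s_0]$, and throughout this interval
\[
|x_i(s)-x_i(0)-bs|\le3\mu k^2\le\ell/2 .
\]
Rotating by $x_1(s)-x_1(0)$ proves the claim.

\emph{Conclusion.} The relation in (P1) is symmetric. By the strong Markov property, with conditional probability at least $1/2$ the process is not $a$-regular at any time in $[\Treg,\Treg+s_0]$. Integrating \eqref{eq:static} over $[0,2N^2]$ gives $\frac{s_0}2\PP[\Treg\le N^2]\le2N^2k^{-10}$.
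\end{proof}

\subsection{Location of the near-minimizers}

Let $\zeta$ be a $9a$-regular configuration with $\big||\zeta|-k\big|\le k^{1/4}$. Let $\xi$ be uniform of the same size, and let $\phi$ be their path \eqref{eq:path}. Put
\[
R=k^{1/16},\qquad\cN=\{z:\phi(z)\le\min\phi+R\}.
\]
Call a site $x$ \emph{safe} if $\cN$ is contained in an arc that has fewer than $N/2$ sites and does not contain $x$.

\begin{lemma}\label{lem:safe}
There is a universal $\beta\in(0,1/16]$ such that $\PP[x\text{ is not safe}]\le Ck^{-\beta}$ for every $x$.
\end{lemma}

\begin{proof}
Let $x'=x+\lfloor N/2\rfloor$, $U=(x-\ell,x+\ell]$ and $U'=(x'-\ell,x'+\ell]$. The rest of the cycle consists of the arcs $V=(x+\ell,x'-\ell]$ and $V'=(x'+\ell,x-\ell]$. Each has fewer than $N/2$ sites. So if $x$ is not safe, then $\cN$ meets $U\cup U'$, or it meets both $V$ and $V'$.

\emph{Step 1: $\cN$ rarely meets $U$ or $U'$.} It suffices to treat $U$. Let $y=x+\ell$, and omit $y$ from the notation $Z_s$. Except with probability $Ck^{-12}$, we have $\xi(U)\le3k^{1/4}$ and $\sum_s|Z_s(\xi)|\le aS$. Assume these bounds, and suppose that $z\in\cN\cap U$. Then for every site $w$,
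\[
\phi(w)\ge\phi(z)-R\ge\phi(y)-\xi(U)-R\ge\phi(y)-4k^{1/4}.
\]
So all the variables
\[
H_s=\frac{\phi(y+\ell_s)-\phi(y)+4k^{1/4}}{2^sk^{1/4}}\qquad(-1\le s\le S)
\]
are nonnegative. They satisfy $H_{-1}=8$ and
\[
H_s=\tfrac12H_{s-1}+Z_s(\xi)-Z_s(\zeta).
\]
This recursion gives $\sum_{s=0}^S|H_s|\le8+20aS$. Hence $\sum_{s=0}^S\big(\frac12|H_{s-1}|+|Z_s(\zeta)|\big)\le20aS$.

Call $s\in\{0,\dots,S\}$ \emph{critical} if $\frac12|H_{s-1}|+|Z_s(\zeta)|\le40a$. We have shown that at least $S/2$ indices are critical. Since $H_s\ge0$, each of them satisfies $Z_s(\xi)\ge-40a$. We bound the probability of these two facts under the Bernoulli law. Whether $s$ is critical is determined by $Z_0(\xi),\dots,Z_{s-1}(\xi)$. By the central limit theorem, $\PP[Z_s(\xi)<-40a]\ge p_0$ for a universal $p_0>0$, once $k$ is large. So the probability is at most $(1-p_0)^{S/2}$. By (B), $\PP[\cN\cap U\ne\emptyset]\le Ck^{-\beta}$ for some universal $\beta>0$.

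\emph{Step 2: $\cN$ rarely meets both $V$ and $V'$.} If it does, then $|\min_V\phi-\min_{V'}\phi|\le R$. Condition on $\xi$ outside $U\cup U'$, and normalize $\phi(x-\ell)=0$. Then $\phi$ is determined on $V'$, and $\phi-\xi(U)$ is determined on $V$. So $\min_V\phi-\min_{V'}\phi$ equals $\xi(U)$ plus a constant.

The conditioning fixes $\xi(U\cup U')$. This number lies in $[3k^{1/4},5k^{1/4}]$ except with probability $Ck^{-12}$, while $|U\cup U'|=4\ell\ge8k^{1/4}$. In that case $\xi(U)$ is hypergeometric with variance at least $ck^{1/4}$, so its point probabilities are at most $Ck^{-1/8}$. The event in question therefore has probability at most $CRk^{-1/8}=Ck^{-1/16}$.
\end{proof}

\begin{lemma}\label{lem:small}
Suppose that $b\ge k^{-1/32}$. Let $\zeta$ be $9a$-regular with $\big||\zeta|-k\big|\le k^{1/4}$. Then for all distinct holes $x,y$ of $\zeta$,
\[
|\nabla_x\nabla_y\psi(\zeta)|\le Ck^{-\beta/2}/b .
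\]
If $z$ is a particle of $\zeta$ and $z+1$ is a hole, then $u_z(\zeta-z)\le Ck^{-\beta}$.
\end{lemma}

\begin{proof}
Use \eqref{eq:second} with $\phi_{00}=\phi$. Given $\xi$, each of $x^*,y^*$ is uniform among at least $N/3$ holes. So each is unsafe with probability at most $\frac3N\sum_z\PP[z\text{ is not safe}]\le Ck^{-\beta}$. All descents of the four paths lie in $\zeta+x+y$. The probability that $g_z>R-2$ for some $z$ in this set is at most $2ke^{-b(R-3)}\le Ck^{-\beta}$.

Thus, except with probability $Ck^{-\beta}$, all sites of $Q$ are safe and all these $g_z$ are at most $R-2$. Assume this. A nonempty intersection of arcs with fewer than $N/2$ sites is an arc, so $\cN$ lies in an arc $\Gamma$ that avoids $Q$. On $\Gamma$ the functions $\one_I$ and $\one_J$ are constant, and the four descent sets agree. A site outside $\cN$ contributes more than $\min\phi+2\ge\min\phi_{ij}$ to the minimum defining $M(\phi_{ij})$. So each of the four minima is attained in $\cN$, and
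\[
M(\phi_{ij})=M(\phi_{00})+i\,\one_I|_\Gamma+j\,\one_J|_\Gamma .
\]
The mixed difference is therefore zero. On the exceptional event we use \eqref{eq:crudeM} and the Cauchy--Schwarz inequality, which gives the first bound.

For the second bound, \eqref{eq:u} gives $u_z(\zeta-z)\le\PP[z\in\cN]+q^R$. A site of $\cN$ is never safe, so Lemma~\ref{lem:safe} applies.
\end{proof}

\subsection{Coalescence}

\begin{proof}[Proof of Proposition~\ref{prop:fast}]
Let $\delta=\beta/64$ and $r=\lceil k^{\beta/16}\rceil$, and assume that $b\ge k^{-\delta}$. Start $\eta$ from the uniform law and $\eta'$ from an arbitrary configuration with $k$ particles.

Let $T_1$ be the first time at which $D_t\le r$. By Lemma~\ref{lem:time}(i), the expected time for $D$ to fall from at most $2^{j+1}r$ to at most $2^jr$ is bounded by $CN^2/(b^22^jr)$. Summing over $j\ge0$ gives
\[
\E T_1\le\frac{CN^2}{b^2r}.
\]

Suppose that $T_1<\Treg$, and let $T_1\le t\le\Treg$. Then $\eta_t$ differs in at most two sites from a $3a$-regular configuration. Every $\zeta$ with $B_t\subset\zeta\subset A_t$ differs from $\eta_t$ in at most $2r$ sites. Since $2r+2\le k^{1/4}$, (P2) shows that $\zeta$ is $9a$-regular. By Lemma~\ref{lem:small}, we may apply Lemma~\ref{lem:time}(ii) from time $T_1$ on, with $\alpha=Ck^{-\beta/2}/b$. We obtain
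\[
\E[\tau\wedge\Treg]\le\frac{CN^2}{b^2}\Big(\frac1r+r^2k^{-\beta/2}\Big)\le CN^2k^{2\delta-\beta/16}=CN^2k^{-2\delta}.
\]
Markov's inequality and Lemma~\ref{lem:reg} now give
\[
\PP[\tau>N^2k^{-\delta}]\le Ck^{-\delta}+Ck^{-3}\le1/4
\]
for $k\ge k_0$. Finally, run any two initial configurations together with one stationary copy. Both agree with that copy at time $N^2k^{-\delta}$ with probability at least $1/2$. Hence $p_k(N^2k^{-\delta})\le1/2$.
\end{proof}

\end{document}
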